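\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\dist}{{\rm dist}}
\newcommand{\spt}{{\rm spt}}
\newcommand{\dv}{{\rm div}}
\newcommand{\rto}{\rightsquigarrow}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill $\Box$\medskip}

\begin{document}
\title{Young's law for Ginzburg-Landau and Landau-de Gennes defects under weak anchoring boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n\ge3$, let $u_\ep$ minimize the Ginzburg-Landau or the Landau-de Gennes energy in a bounded smooth domain $\Omega\subset\R^n$, under weak anchoring of strength $\ep^{-\alpha}$ with $\alpha>0$. We prove that the defects of $u_\ep$ converge to a solution of a capillarity problem in codimension two, in which area on $\partial\Omega$ has relative cost $\min\{1,2\alpha\}$. For $\alpha<\frac12$ the defects wet the boundary, and they leave it along a set of finite $(n-3)$-dimensional measure at the angle $\arccos 2\alpha$. For the Landau-de Gennes model in dimension three we also show that the angle depends on the scale: at distance $\ep^\beta$ from a contact point, $0<\beta<\alpha$, its cosine is $2(\alpha-\beta)/(1-\beta)$.
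\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge 3$, be a bounded smooth domain. We study the energy
\begin{equation}\label{energy}
F_\ep(u,\overline\Omega)=\int_\Omega e_\ep(u)+\frac{\lambda_\ep}2\int_{\partial\Omega}|u-g|^2,
\qquad e_\ep(u)=\frac12|\nabla u|^2+\frac{f(u)}{\ep^2},
\end{equation}
in the following two cases. In each of them $N=f^{-1}(0)$ and $G=\pi_1(N)$.
\begin{itemize}
\item[(GL)] $u$ takes values in $\R^2$ and $f(u)=\frac14(1-|u|^2)^2$. Then $N=\mathbb S^1$ and $G=\Z$. We set $\tau=\pi$.
\item[(LdG)] $u$ takes values in the symmetric traceless $3\times3$ matrices, and $f(u)=-\frac a2{\rm tr}\,u^2-\frac b3{\rm tr}\,u^3+\frac c4({\rm tr}\,u^2)^2+{\rm const}$, with $a,b,c>0$ and $\min f=0$. Then $N=\{s_+(e\otimes e-\frac13 \mathbb I):|e|=1\}\cong\mathbb{RP}^2$ for some $s_+>0$, and $G=\Z_2$. We set $\tau=\frac\pi2s_+^2$.
\end{itemize}
The anchoring data $g:\partial\Omega\to N$ is smooth, and the anchoring strength satisfies
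\begin{equation}\label{strength}
\lim_{\ep\to0}\frac{\log\lambda_\ep}{|\log\ep|}=\alpha\in(0,\infty].
\end{equation}

Minimizers under the Dirichlet condition $u=g$ are well understood. After the work of Bethuel-Brezis-H\'elein \cite{BBH} in the plane, it was shown by Rivi\`ere \cite{Ri}, Lin-Rivi\`ere \cite{LR} and Alberti-Baldo-Orlandi \cite{ABO} (see also Jerrard-Soner \cite{JS}) that the energy in (GL) concentrates on an area minimizing current of codimension two. For (LdG) and other vacuum manifolds, the corresponding results are due to Canevari \cite{C}, Canevari-Orlandi \cite{CO1,CO2} and Canevari-Fu-Wang \cite{CFW}.

Weak anchoring allows a defect to sit on the boundary, where it has a wider core. Boundary vortices of this kind were analyzed by Kurzke \cite{K}, and they are related to the line tension effect of Alberti-Bouchitt\'e-Seppecher \cite{ABS}. For (GL) with $n=2$, Alama-Bronsard-Galv\~ao-Sousa \cite{ABG} found that a boundary vortex costs $2\alpha$ times as much as an interior one. Consequently all vortices of a minimizer are on $\partial\Omega$ if $\alpha<\frac12$, and all are in $\Omega$ if $\alpha>\frac12$. Bauman-Phillips-Wang \cite{BPW} began the study of $n\ge3$, with the aim of extending \cite{ABG} and of approaching (LdG) in dimension three. They extended the compactness theory of Bethuel-Brezis-Orlandi \cite{BBO} to weakly anchored solutions of (GL), and asked whether the concentration set meets $\partial\Omega$ in a set of dimension $n-3$. Their results do not locate the defects, nor do they describe how the defects meet the boundary.

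In this paper we answer these questions for minimizers, in both models. An extended defect need not choose between the interior and the boundary, and its two parts are joined according to a law of capillary type.

Put $d=n-2$. We use rectifiable $d$-chains $T$ with coefficients in $G$, that is, integral currents for (GL) and flat chains mod $2$ for (LdG). We write $\|T\|$ for the mass measure and $\M(T)$ for the mass. The map $g$ determines an element of $H^1(\partial\Omega;G)$, whose Poincar\'e dual is a $d$-cycle in $\partial\Omega$. Let $[g]$ be the set of cycles of finite mass in $\overline\Omega$ that are homologous to it in $\overline\Omega$. This class is the obstruction to extending $g$ to $\Omega$ without defects of codimension two. For $0<\sigma\le1$ define
$$\|T\|_\sigma=\|T\|\llcorner\Omega+\sigma\|T\|\llcorner\partial\Omega,\qquad \M_\sigma(T)=\|T\|_\sigma(\overline\Omega).$$
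The notation $u_i\rto T$, defined in section 2, means that the homotopy class of $u_i$ on a typical loop converges to the linking number of that loop with $T$.

\begin{theorem}\label{thm1}
Consider {\rm(GL)} or {\rm(LdG)} with $n\ge3$. Assume \eqref{strength}, and let $\sigma=\min\{1,2\alpha\}$. If $u_\ep$ minimizes $F_\ep$, then
$$\lim_{\ep\to0}\frac{F_\ep(u_\ep,\overline\Omega)}{|\log\ep|}=\tau\min_{T\in[g]}\M_\sigma(T).$$
Every sequence $\ep_i\to0$ has a subsequence along which $u_{\ep_i}\rto T$ for a minimizer $T$ of $\M_\sigma$ in $[g]$, and
$$\frac1{|\log\ep_i|}\Big(e_{\ep_i}(u_{\ep_i})\,dx+\frac{\lambda_{\ep_i}}2|u_{\ep_i}-g|^2\,dH^{n-1}\llcorner\partial\Omega\Big)\rightharpoonup\tau\|T\|_\sigma$$
as Radon measures on $\overline\Omega$.
\end{theorem}

In fact we prove that $F_\ep/|\log\ep|$ $\Gamma$-converges to $\tau\M_\sigma$. For $\alpha\ge\frac12$ the limit is the same as under the Dirichlet condition. For $\alpha<\frac12$ it is a free boundary problem, whose free boundary is the {\it contact set}
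$$\mathcal C=\partial\Omega\cap\spt(T\llcorner\Omega).$$
For $0<\sigma<1$, a {\it $\sigma$-wedge} is a curve in $\overline{\R^3_+}$ made of two rays with a common vertex on the plane $\partial\R^3_+$. One ray lies in the plane and has a unit direction $e'$, and the other has direction $-\sigma e'+\sqrt{1-\sigma^2}\,e_3$. Thus the curve runs along the plane and leaves it at the angle $\arccos\sigma$.

\begin{theorem}\label{thm2}
Let $[g]\ne0$, and let $T$ minimize $\M_\sigma$ in $[g]$. Then $\|T\|(\partial\Omega)>0$. If $\sigma<1$, the following statements also hold.
\begin{itemize}
\item[{\rm(a)}] $H^{n-3}(\mathcal C)<\infty$. If $n=3$, then $\mathcal C$ is finite, $T\llcorner\Omega$ is a finite union of segments, and $T\llcorner\partial\Omega$ is geodesic away from $\mathcal C$.
\item[{\rm(b)}] {\rm(Young's law.)} At each point of $\mathcal C$ outside a set of Hausdorff dimension at most $n-4$, the chain $T$ has a tangent cone of the form $\R^{n-3}\times(kW+lL)$. Here $W$ is a $\sigma$-wedge, $L$ is the line that contains its flat ray, and $k\ge1$, $l\ge0$ are integers. For {\rm(LdG)}, $k=1$ and $l=0$. If $n=3$, every tangent cone at every point of $\mathcal C$ has this form.
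\item[{\rm(c)}] {\rm(Complete wetting.)} There is $\sigma_*=\sigma_*(\Omega,g)>0$ such that $T\llcorner\Omega=0$ if $\sigma<\sigma_*$.
\end{itemize}
\end{theorem}

So, for minimizers with $[g]\neq0$, the concentration set always meets $\partial\Omega$ in dimension $n-2$. The dimension $n-3$ proposed in \cite{BPW} is the right bound for the contact set instead. In contrast with the planar case, $\alpha<\frac12$ does not force all defects onto the boundary: Remark \ref{example} gives domains with $\mathcal C\ne\emptyset$. For Young's law in codimension one, see \cite{DM}.

Our last result describes the minimizers $u_\ep$ themselves near a contact point, at scales that the limit $T$ does not see.

\begin{theorem}\label{thm3}
Consider {\rm(LdG)} with $n=3$ and $0<\alpha<\frac12$. Let $u_{\ep_i}\rto T$ be as in Theorem \ref{thm1}, and let $x_0\in\mathcal C$. Then there are points $x_i\in\partial\Omega$, $x_i\to x_0$, with the following property. For every $\beta\in(0,\alpha)$, each subsequence of the rescaled maps $u_{\ep_i}(x_i+\ep_i^\beta\,\cdot)$ has a further subsequence whose defects converge to a $\sigma_\beta$-wedge $W$ with vertex $0$, where
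\begin{equation}\label{running}
\sigma_\beta=\frac{2(\alpha-\beta)}{1-\beta}.
\end{equation}
Their energy measures, divided by $(1-\beta)|\log\ep_i|$, converge to $\tau\|W\|_{\sigma_\beta}$.
\end{theorem}

In other words, a disclination line leaves the wall almost perpendicularly at the scale of the extrapolation length $1/\lambda_\ep$. It then bends, and its angle $\gamma$ at distance $r$ obeys
$$\cos\gamma\approx\frac{2\log(\lambda_\ep r)}{\log(r/\ep)}.$$
This is a static counterpart of the logarithmic dependence of the apparent angle of a moving contact line \cite{Cox}.

The proofs use three ingredients besides the Dirichlet theory of \cite{CO2}. The first is a version of the ball construction of Jerrard \cite{J} and Sandier \cite{S} with two core sizes. The second is a gluing lemma that tolerates defects on the boundary. It adapts the method of Luckhaus \cite{Lu}, which was applied to (LdG) in \cite{C}. The third is an iteration over dyadic scales. The limit problem changes from one scale to the next, but wedges are isolated among its minimizers, uniformly in $\sigma$.

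All three theorems concern minimizers. For general solutions of (GL), already the interior density need not be quantized \cite{PS}, and we make no claim about them. Data $g_\ep\to g$ in $C^1$, as in \cite{BPW}, are covered. Indeed, a field of rotations bounded in $C^1$ takes $g_\ep$ to $g$ and changes the energy by $O(|\log\ep|^{1/2})$.

In section 2 we define the convergence of defects. Section 3 contains the lower bound. In section 4 we prove the gluing lemma, the upper bound and Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in sections 5 and 6.

\section{Convergence of defects}

We use the following standard properties of both models. One has $f\ge c\,\dist^2(\cdot,N)$ everywhere, and $f\le C\,\dist^2(\cdot,N)$ on bounded sets. The nearest point projection $\Pi$ onto $N$ is smooth near $N$. A group of rotations acts transitively on $N$ and preserves $f$. Through each point of $N$ there passes a closed geodesic that generates $G$, of length $\ell$ with $\ell^2=4\pi\tau$, and every loop of class $a\in G$ has length at least $|a|\ell$. For $G=\Z_2$ we put $|a|=1$ if $a\ne0$. Finally, projection onto a large ball decreases each term of \eqref{energy}, so minimizers exist and are uniformly bounded.

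Fix sequences $\ep_i\to0$ and $\lambda_i$ that satisfy \eqref{strength}, and set
$$\La_i=|\log\ep_i|,\qquad\delta_i=\max\{\ep_i,1/\lambda_i\}.$$
Then $|\log\delta_i|/\La_i\to\min\{1,\alpha\}$. We often omit the index $i$. We write $F(u,A)$ for the energy in a set $A$, including the surface term on $A\cap\partial\Omega$. A sequence $u_i$ is {\it admissible} if it is bounded in $L^\infty$ and $F(u_i,\overline\Omega)\le C\La_i$. Its energy measures are $\mu_i=F(u_i,\cdot)/\La_i$.

Let $t$ be the distance to $\partial\Omega$. Extend $g$ to a two-sided collar of $\partial\Omega$ so that it is constant along normals, and let $\Omega'$ be the union of $\Omega$ and this collar. Define $\widetilde u$ on $\Omega'$ by
$$\widetilde u=g\ \ {\rm outside}\ \Omega,\qquad \widetilde u=g+\frac t\delta(u-g)\ \ {\rm in}\ \Omega\cap\{t<\delta\},\qquad\widetilde u=u\ \ {\rm elsewhere}.$$
A {\it rectangle} in a smooth chart of $\Omega'$ is a set $R=[a_1,b_1]\times[a_2,b_2]\times\{z\}$, up to a permutation of the coordinates. We measure sets of rectangles by Lebesgue measure in these $n+2$ parameters, always locally. Let $\deg(u,R)\in G$ be the class of the loop $\Pi\widetilde u|_{\partial R}$ when this loop is defined. Let $T\cdot R\in G$ be the intersection number. We write
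$$u_i\rto T\quad\mbox{if, in every chart, }\deg(u_i,R)\to T\cdot R\ \mbox{ in measure}.$$

\begin{lemma}\label{collar}
If $u_i$ is admissible, then $\int_{\Omega'}e_{\delta_i}(\widetilde u_i)\le C|\log\delta_i|$. Outside a set of rectangles of measure $o(1)$, both $\dist(\widetilde u_i,N)$ and $|u_i-\widetilde u_i|$ tend to zero uniformly on $\partial R\cap\Omega$.
\end{lemma}
\pf Integration along normals gives
$$\int_{\Omega\cap\{t<\delta\}}|u-g|^2\le C\delta\int_{\partial\Omega}|u-g|^2+C\delta^2\int_\Omega|\nabla u|^2\le C\delta^2\La.$$
Since $f(\widetilde u)\le C|u-g|^2$ in $\Omega\cap\{t<\delta\}$ and $\delta\ge\ep$, the first assertion follows. Let $\phi=\dist(\widetilde u,N)+|u-\widetilde u|$, extended across $\partial\Omega$ by reflection. It satisfies $\int(|\nabla\phi|^2+\delta^{-2}\phi^2)\le C\La$. By Fubini's theorem, the same integral over $\partial R$ is at most $\La^2$ outside a set of rectangles of measure $O(1/\La)$. For the remaining rectangles $\sup_{\partial R}\phi^2\le C\delta\La^2$. \qed

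Hence, for most $R$, the degree can be computed from $u_i$ itself. One follows $\Pi u_i$ on $\partial R\cap\Omega$ and closes the path with $g$, using short arcs of $N$ at the crossing points.

We quote the Dirichlet theory in the following form.

\begin{theorem}[Canevari-Orlandi]\label{CO}
Let $\delta_i\to0$.
\begin{itemize}
\item[{\rm(i)}] Let $w_i$ be bounded in $L^\infty(U)$, $U\subset\R^n$ open, with $\int_Ue_{\delta_i}(w_i)\le C|\log\delta_i|$. Then there are a subsequence and a rectifiable $d$-chain $T$, of locally finite mass and without boundary in $U$, such that in every chart the class of $\Pi w_i|_{\partial R}$ converges in measure to $T\cdot R$. If $U=\Omega'$ and $w_i=g$ outside $\Omega$, then $T\in[g]$.
\item[{\rm(ii)}] For every $T\in[g]$ there is a bounded sequence $w_i\in H^1(\Omega')$, with $w_i=g$ outside $\Omega$, that converges to $T$ in the sense of {\rm(i)} and satisfies $|\log\delta_i|^{-1}e_{\delta_i}(w_i)\,dx\rightharpoonup\tau\|T\|$.
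\end{itemize}
\end{theorem}

This is Theorem C of \cite{CO2}, together with its local form proved there; for (GL) see also \cite{ABO,JS}. In \cite{CO2} convergence means $\int\mathbb F({\bf S}_y(w_i)-T)\,dy\to0$. Here $\mathbb F$ is the flat norm and ${\bf S}_y(w)$, for $y$ in a small ball, is the topological singular set of \cite{CO1}. The number ${\bf S}_y(w)\cdot R$ is the class of $\Pi w|_{\partial R}$ whenever $w(\partial R)$ is close to $N$. By slicing, the set of rectangles with $A\cdot R\neq0$ has measure at most $C\,\mathbb F(A)$ for any cycle $A$. This gives the form above. By Lemma \ref{collar} and (i), every admissible sequence has a subsequence with $u_i\rto T\in[g]$.

We also use the {\it half-space model}, in which $\Omega=\R^n_+$ and $g\equiv g_0\in N$. There we put
$$Q_\rho=(-\rho,\rho)^{n-1}\times[0,\rho),\qquad P_0=\{y_{n-1}=y_n=0\}.$$
Near $x_0\in\partial\Omega$, take Fermi coordinates with origin $x_0$, orthonormal at $x_0$, whose last coordinate is $t$. Choose a smooth field of rotations $\mathcal R$, constant along normals, with $\mathcal Rg_0=g$. For a boundary point $x$ near the origin, let
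$$u^{x,r}(y)=\mathcal R(x+ry)^{-1}u(x+ry).$$
We evaluate $u^{x,r}$ with the half-space energy and the parameters $\ep/r$ and $\lambda r$. This transformation preserves degrees, and for $A\subset Q_1$
\begin{equation}\label{rescale}
\big|F(u^{x,r},A)-r^{-d}F(u,x+rA)\big|\le C(|x|+r)\big(1+F(u^{x,r},A)\big).
\end{equation}

Suppose now that $u_i\rto T$ and $\mu_i\rightharpoonup\mu$. At $\|T\|$-a.e.\ point $x_0$, the density $\theta=d\mu/d\|T\|$ exists, and the blow-ups of $T$ converge to a plane with a multiplicity $a\in G$. At $\|T\|$-a.e.\ point of $\partial\Omega$ this plane is tangent to $\partial\Omega$, and we choose the coordinates so that it is $P_0$. Let $r_k\to0$, and let $i_k\to\infty$ sufficiently fast. Then the maps $v_k=u_{i_k}^{0,r_k}$ have parameters that satisfy \eqref{strength} with the same $\alpha$, and
\begin{equation}\label{blowup}
\deg(v_k,R)\to aP_0\cdot R\ \mbox{ in measure},\qquad \frac{F(v_k,\cdot)}{\log(r_k/\ep_{i_k})}\rightharpoonup\theta|a|\,H^d\llcorner P_0,
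\end{equation}
for rectangles in the standard coordinates. The same holds at interior points, without the surface term.

\section{The lower bound}

From now on $\sigma=\min\{1,2\alpha\}$, unless stated otherwise. We begin in dimension two.

\begin{lemma}\label{balls}
Let $u_i$ be admissible on $(-1,1)\times[0,1)$ in the half-plane model. Suppose that $\deg(u_i,R)=a$ for a set of rectangles $R\subset(-\frac34,\frac34)^2$ whose measure is bounded below. Then
$$F(u_i,(-1,1)\times[0,1))\ge(\sigma\tau|a|-o(1))\La_i.$$
For maps on the full square $(-1,1)^2$, without surface term, the same holds with $\sigma$ replaced by $1$.
\end{lemma}
\pf By approximation we may assume that $u$ is smooth. Extend it evenly across the axis, and fix a small $\eta>0$. We have $\int\dist(u,N)|\nabla u|\le C\ep\La$. By the coarea formula, $\{\dist(u,N)=s\}$ has length at most $C_\eta\ep\La$ for some regular value $s\in(\eta/2,\eta)$. Also, $\{\dist(u,N)\geq s\}$ has area $o(1)$. Hence
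$$\{\dist(u,N)\ge\eta\}\cap[-\tfrac78,\tfrac78]^2$$
is covered by finitely many discs of total radius at most $C_\eta\ep\La$. On the axis, the set $\{|u-g_0|>\eta/2\}$ has length at most $C_\eta\delta\La$. So the part of $\{|u-g_0|\ge\eta\}$ on the segment $[-\frac78,\frac78]$ of the axis is covered by a second finite family of discs, centered on the axis, of total radius at most $C_\eta\delta\La$.

Recall the growth process of \cite{J,S}. At time $s$ the discs have been dilated about their centers at the common rate $e^s$. Whenever discs meet, they are replaced by one disc that contains them and whose radius is the sum of their radii. The total radius is thus multiplied by $e^s$. We keep the family symmetric with respect to the axis. Then each disc is either disjoint from the axis (an {\it interior disc}) or centered on it (a {\it boundary disc}). We count energy only in the upper half-plane, and only for discs contained in $[-\frac78,\frac78]^2$.

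\smallskip
\noindent{\bf Step 1}. Grow the first family for the time $s_1=\log(\delta/\ep)$. On a circle of radius $r$ that bounds an interior disc $B$, we have $|\nabla u|^2\ge(1-C\eta)|\nabla\Pi u|^2$, so
\begin{equation}\label{circle}
\frac12\int_{\partial B}|\nabla u|^2\ge(1-C\eta)\frac{(|\deg B|\,\ell)^2}{4\pi r}\ge(1-C\eta)\frac{\tau|\deg B|}r.
\end{equation}
Degrees add under merging, and the ancestors of an interior disc are interior discs. Therefore each interior disc at the end of this step contains energy at least $(1-C\eta)\tau|\deg B|s_1$.

\smallskip
\noindent{\bf Step 2}. Add the second family and merge. The total radius is at most $C_\eta\delta\La$. Now grow for the time $s_2=\log(1/(\delta\La^2))$. The half-circle of a boundary disc has its endpoints mapped within $\eta$ of $g_0$. Closing it with short arcs defines $\deg B$, which is again additive. The half-circle has length $\pi r$, so
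\begin{equation}\label{halfcircle}
\frac12\int_{\partial B\cap\R^2_+}|\nabla u|^2\ge(1-C\eta)\frac{(|\deg B|\,\ell-C\eta)_+^2}{2\pi r}\ge(1-C\eta)\frac{2\tau|\deg B|}r.
\end{equation}
We claim that at time $s\in[0,s_2]$ of this step each disc contains energy at least
$$(1-C\eta)\tau|\deg B|\cdot\begin{cases}s_1+s&\mbox{if $B$ is an interior disc},\\ \min\{2s,\,s_1+s\}&\mbox{if $B$ is a boundary disc}.\end{cases}$$
For $s=0$ this is Step 1. The claim is preserved during growth by \eqref{circle} and \eqref{halfcircle}. It is preserved under merging, because the first bound dominates the second and a boundary disc never becomes part of an interior one.

The final discs have total radius at most $C_\eta/\La$. So we can choose a rectangle $R$ with $\deg(u,R)=a$ whose boundary misses them and satisfies the conclusion of Lemma \ref{collar}. The degrees of the interior discs in $R\cap\R^2_+$ and of the boundary discs in $R$ add up to $a$. Since $\min\{2s_2,s_1+s_2\}/\La\to\sigma$, the first assertion follows on letting $\eta\to0$. For the second assertion, use interior discs only. \qed

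\begin{proposition}\label{lower}
If $u_i$ is admissible, $u_i\rto T$ and $\mu_i\rightharpoonup\mu$, then $\mu\ge\tau\|T\|_\sigma$. The same holds locally in the half-space model.
\end{proposition}
\pf Take a point of $\partial\Omega$ at which \eqref{blowup} holds, and write $\La_k'=\log(r_k/\ep_{i_k})$. Slice $Q_1$ by the half-squares $\{z\}\times(-1,1)\times[0,1)$, $z\in(-1,1)^d$. For $z$ outside a set of measure $o(1)$, the degree of $v_k$ is $\pm a$ on most rectangles of the slice that contain the point $(z,0,0)$ in their interior. For such $z$, either the slice has energy at least $\tau|a|\La_k'$, or Lemma \ref{balls} applies. In both cases its energy is at least $(\sigma\tau|a|-o(1))\La_k'$. Integrating in $z$ and using \eqref{blowup}, we get $\theta\ge\sigma\tau$. At interior points the same argument gives $\theta\ge\tau$. \qed

\section{A gluing lemma and the proof of Theorem \ref{thm1}}

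\begin{lemma}\label{glue}
Let $\frac12\le\rho<\rho'<1$, and let $u_i$, $v_i$ be admissible on $Q_{\rho'}$ in the half-space model. Assume that $\deg(u_i,R)-\deg(v_i,R)\to0$ in measure, for the rectangles in the standard coordinates that are disjoint from $\overline Q_\rho$. In the case {\rm(GL)}, assume also that both energies are $o(\La_i)$ on compact subsets of $Q_{\rho'}\setminus P_0$. Then there is an admissible sequence $w_i$, equal to $u_i$ outside a compact subset of $Q_{\rho'}$, such that
\begin{equation}\label{glued}
F(w_i,Q_{\rho'})\le F(v_i,Q_{\rho'})+F(u_i,Q_{\rho'}\setminus Q_\rho)+o(\La_i).
\end{equation}
\end{lemma}
\pf It suffices to prove \eqref{glued} with an additional error $Ch\La$ for each small fixed $h>0$, where $C$ does not depend on $h$. We call $\{y_n=0\}$ the wall.

\smallskip
\noindent{\bf Step 1}. {\it Choice of a grid.} There is an integer $k$, with $\rho<kh<(k+1)h<\rho'$, such that the layer $Q_{(k+1)h}\setminus Q_{kh}$ carries at most $Ch\La$ of the energy of $u$ and $v$. Cut the half-space by the hyperplanes $y_j=(m+\omega_{j,m})h$, $m\in\Z$, $1\le j\le n$, where the $\omega_{j,m}$ are independent and uniform in $[\frac14,\frac34]$. Let $P$ be the grid box with $Q_{kh}\subset P\subset Q_{(k+1)h}$, and let $K$ be the union of its top and lateral faces. Then $K$ is a cell complex homeomorphic to an $(n-1)$-disc, and its boundary $K_0$ lies in the wall.

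For a cell $c$ of $K$ that is not contained in the wall, with $\dim c\ge1$, let $F(u,c)$ be the energy of $u|_c$. It includes the surface term on the face of $c$ in the wall, if there is one. By Fubini's theorem, Lemma \ref{collar} and the hypotheses, for large $i$ the grid can be chosen with the following properties:
\begin{itemize}
\item[(1)] the restrictions of $u$ and $v$ to the cells are in $H^1$, have compatible traces, and
$$\sum_ch^{n-\dim c}\big(F(u,c)+F(v,c)\big)\le Ch\La;$$
\item[(2)] $u$ and $v$ have the same degree on each $2$-cell, where for a cell that touches the wall the loop is closed through $g_0$;
\item[(3)] in the case (GL), the total energy on the edges is $o(\La)$.
\end{itemize}
For (3), note that all edges not contained in the wall are at distance at least $h/4$ from $P_0$. We now construct $w$ on $K\times[0,h]$, with $w=u$ on $K\times\{0\}$ and $w=v$ on $K\times\{h\}$.

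\smallskip
\noindent{\bf Step 2}. {\it Cells of dimension two.} Let $K^1$ be the union of the edges not contained in the wall. By (1), $\dist^2(u,N)+\dist^2(v,N)\le C_h\ep\La$ on $K^1$, and $u$, $v$ are close to $g_0$ at the vertices in $K_0$. For each vertex $z$ choose a path $p_z:[0,h]\to N$ from $\Pi u(z)$ to $\Pi v(z)$, taking the shortest one if $z\in K_0$. Together with $\Pi u$ and $\Pi v$, these paths define a loop in $N$ on $\partial(e\times[0,h])$ for each edge $e\subset K^1$.

The classes of these loops form a cochain in $C^1(K,K_0;G)$, which is a cocycle by (2). Since $n\ge3$, we have $H^1(K,K_0;G)=0$. So we can change the paths at the vertices outside $K_0$ to make all the loops null-homotopic. We take each $p_z$ of constant speed and shortest in its homotopy class. For (LdG) its length is then bounded. For (GL) its length is at most $C$ plus the lengths of $\Pi u|_{K^1}$ and $\Pi v|_{K^1}$, because $z$ is joined to $K_0$ within $K^1$. By (3) this is $o(\La^{1/2})$.

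Each loop has an $N$-valued extension $p$ to $e\times[0,h]$ with Dirichlet energy $o(\La)$. For (GL), lift the loop to $\R$ and extend harmonically. For (LdG), lift it to $\mathbb S^2$. The lift is bounded and has energy $O(\La)$, so the square of its $H^{1/2}$-seminorm is $O(\La^{1/2})$. By \cite[Theorem 6.2]{HL}, it has an $\mathbb S^2$-valued extension with energy $O(\La^{1/2})$.

It remains to add the normal part $\nu$. It equals $u-\Pi u$ on $e\times\{0\}$ and $v-\Pi v$ on $e\times\{h\}$. On the other two sides, let it decrease linearly to zero within distance $\ep$ of the corners. Then $\int(|\nu'|^2+\ep^{-2}|\nu|^2)\le C_h\La$ over the boundary of $e\times[0,h]$. So $\nu$ has an extension, supported in an $\ep$-collar, for which the corresponding area integral is at most $C_h\ep\La$. Put $w=p+\nu$. On a side $\{z\}\times[0,h]$ with $z\in K_0$ we have $|w-g_0|\le C(|u(z)-g_0|+|v(z)-g_0|)$. Hence
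\begin{equation}\label{twocells}
F(w,e\times[0,h])\le o(\La)+Ch\big(F(u,e)+F(v,e)\big).
\end{equation}

\smallskip
\noindent{\bf Step 3}. {\it Cells of higher dimension.} Let $\dim c\ge2$. By induction, $w$ is defined on the faces of $c\times[0,h]$ that are not in the wall. Extend it homogeneously of degree zero. Use the center of $c\times[0,h]$ if this cell does not touch the wall, and the center of its face in the wall if it does. Since the dimension is at least three, each of the three terms of the energy is at most $Ch$ times the same term on those faces. By \eqref{twocells} and (1),
$$F(w,K\times[0,h])\le C\sum_ch^{n-\dim c}\big(F(u,c)+F(v,c)\big)+o(\La)\le Ch\La+o(\La).$$
Transfer $w$ to $P\setminus(1-h)P$ by the map $(y,s)\mapsto(1-s)y$, which is uniformly bi-Lipschitz and preserves the wall. Set $w=u$ outside $P$, and $w(y)=v(y/(1-h))$ in $(1-h)P$. This contraction does not increase the energy of $v$, so the estimate follows. \qed

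\begin{proposition}\label{upper}
For every $T\in[g]$ there is an admissible sequence with $u_i\rto T$ and $\mu_i\rightharpoonup\tau\|T\|_\sigma$.
\end{proposition}
\pf By Proposition \ref{lower}, it suffices to obtain $u_i\rto T$ with $\limsup\mu_i(\overline\Omega)\le\tau\M_\sigma(T)$. Let $w_i$ be given by Theorem \ref{CO}(ii) with the parameters $\ep_i$. Its surface energy vanishes, and $w_i\rto T$ by Lemma \ref{collar}. This settles the case $\alpha\ge\frac12$. Assume $\alpha<\frac12$, so that $\delta_i=1/\lambda_i$ for large $i$.

First we describe a flat boundary defect of multiplicity $a$ in the half-space model. Let $\varphi:\R/2\pi\Z\to N$ be a closed geodesic of length $\ell$ with $\varphi(0)=g_0$, and put
$$v(y)=\varphi\Big(\pm2\sum_{k=1}^{|a|}\arg\big(y_{n-1}-k/\La+\sqrt{-1}\,(y_n+\delta)\big)\Big).$$
With the right choice of sign, $v\rto aP_0$. The potential vanishes. The surface energy is at most $C\lambda\int_\R\min\{1,\delta^2/s^2\}\,ds\le C$. The Dirichlet energy is bounded away from $P_0$, and per unit area of $P_0$ it equals
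$$|a|\cdot\frac12\Big(\frac\ell\pi\Big)^2\pi|\log\delta|+O(\log\La)=(\sigma\tau|a|+o(1))\La.$$

Next let $x_0\in\partial\Omega$ be a point at which \eqref{blowup} holds for $w_i$, with $\theta=\tau$. Let $Q(x_0,r)$ be the set $Q_r$ in the corresponding Fermi coordinates. Let $m_i(r)$ be the least energy in $Q(x_0,r)$ among maps that equal $w_i$ outside this set. We claim that
\begin{equation}\label{cell}
\limsup_{r\to0}\ \limsup_{i\to\infty}\frac{m_i(r)}{\La_i\,\|T\|(Q(x_0,r))}\le\sigma\tau.
\end{equation}
Choose $r_k\to0$ and $i_k\to\infty$ that realize the left side, with $i_k$ so large that \eqref{blowup} holds. Lemma \ref{glue} applies to $w_{i_k}^{0,r_k}$ and the maps $v$ above. Together with \eqref{rescale}, it bounds the left side of \eqref{cell} by $\sigma\tau+\tau(1-\rho^d)$. Letting $\rho\to1$ proves the claim.

Fix $\eta>0$. By \eqref{cell} and Vitali's covering theorem, there are finitely many sets $Q^j=Q(x_j,r_j)$ with disjoint closures and the following properties:
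\begin{itemize}
\item $r_j\le\eta$, and the $Q^j$ cover $\partial\Omega$ up to a set of $\|T\|$-measure $\eta$;
\item $\|T\|(Q^j)\ge r_j^d$, and $\|T\|$ does not charge the top or the sides of $Q^j$;
\item the inner upper limit in \eqref{cell} is less than $\sigma\tau+\eta$ for each $Q^j$.
\end{itemize}
Replace $w_i$ in each $Q^j$ by a minimizer for $m_i(r_j)$. The resulting maps $w_i^\eta$ are uniformly bounded and satisfy
$$\limsup_{i\to\infty}\frac{F(w_i^\eta,\overline\Omega)}{\La_i}\le\tau\M_\sigma(T)+C\eta(1+\M(T)).$$
In any chart, the rectangles whose boundary meets some $Q^j$ have measure at most $C\sum_jr_j^{n-1}\le C\eta\M(T)$. On all other rectangles the degree is unchanged. A diagonal sequence with $\eta\to0$ therefore has the required properties. \qed

\noindent{\bf Proof of Theorem \ref{thm1}}. By Proposition \ref{upper}, $\limsup F(u_{\ep_i},\overline\Omega)/\La_i\le\tau\inf_{[g]}\M_\sigma$. Thus the minimizers form an admissible sequence. After passing to a subsequence, $u_{\ep_i}\rto T\in[g]$ and $\mu_i\rightharpoonup\mu$. Proposition \ref{lower} gives $\mu\ge\tau\|T\|_\sigma$. Comparing total masses shows that $T$ is a minimizer and that $\mu=\tau\|T\|_\sigma$. \qed

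\section{Young's law for the limit problem}

In this section $0<\sigma\le1$ is arbitrary and $T$ minimizes $\M_\sigma$ in $[g]$. We write $\nabla^T$ and $\dv_T$ for derivatives along the tangent planes of $T$. Flows that preserve $\partial\Omega$ preserve $[g]$, so
\begin{equation}\label{stationary}
\int\dv_TX\,d\|T\|_\sigma=0\qquad\mbox{for every smooth field $X$ tangent to $\partial\Omega$}.
\end{equation}
We record three consequences.

First, the interior monotonicity formula gives
\begin{equation}\label{density}
\|T\|(B_\rho(y))\ge\omega_d\rho^d\qquad\mbox{for }y\in\Omega\cap\spt T,\ \rho\le t(y).
\end{equation}
Second, for $x\in\partial\Omega$ there is a field tangent to $\partial\Omega$ that agrees with $y-x$ to first order at $x$. Using its radial cut-offs in \eqref{stationary}, one finds that $e^{Cr}r^{-d}\|T\|_\sigma(B_r(x))$ is nondecreasing for small $r$, as in \cite{GJ}. Third, let $Y$ be a smooth field equal to $\nabla t$ near $\partial\Omega$. Taking $X=\min\{t/s,1\}Y$, after smoothing, we obtain for a.e.\ small $s$
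\begin{equation}\label{flux}
\frac1s\int_{\{0<t<s\}}|\nabla^Tt|^2\,d\|T\|=-\int_\Omega\min\{t/s,1\}\,\dv_TY\,d\|T\|\le C.
\end{equation}

The next two lemmas use that it is profitable to press $T$ onto the boundary when $\sigma<1$. If $\Phi:\overline\Omega\to\overline\Omega$ is Lipschitz, homotopic to the identity, and fixes $\partial\Omega$, then minimality gives
\begin{equation}\label{push}
\|T\|(\Omega)\le\sigma\int_{\Omega\cap\{\Phi\in\partial\Omega\}}J_T\Phi\,d\|T\|+\int_{\Omega\cap\{\Phi\in\Omega\}}J_T\Phi\,d\|T\|.
\end{equation}

\begin{lemma}\label{layer}
If $\sigma<1$, then $\|T\|(\{0<t\le s\})\le Cs$ for small $s$.
\end{lemma}
\pf Let $\Phi$ move points along normals. It sends the height $t$ to $0$ if $t\le s$, to $2(t-s)$ if $s\le t\le2s$, and to $t$ if $t\ge2s$. Then $J_T\Phi\le1+Cs$ in the first region, and $J_T\Phi\le1+Cs+C|\nabla^Tt|^2$ in the second. By \eqref{push} and \eqref{flux},
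$$(1-\sigma)\|T\|(\{0<t\le s\})\le Cs\,\M(T)+C\int_{\{0<t<2s\}}|\nabla^Tt|^2\,d\|T\|\le Cs.$$
\qed

\begin{lemma}\label{nondeg}
Let $\sigma\le\sigma_1<1$. There are $c,r_0>0$, depending only on $\Omega$ and $\sigma_1$, such that
$$m(x,r):=\|T\|(\Omega\cap B_r(x))\ge cr^d\qquad\mbox{for }x\in\mathcal C,\ r\le r_0.$$
Moreover, every tangent cone of $T$ at a point of $\mathcal C$ has positive mass in the open half-space.
\end{lemma}
\pf Let $x\in\partial\Omega$, and suppose that $t\le\kappa r$ on $\spt T\cap B_{3r/4}(x)$. Let $\zeta$ be a cut-off function that equals $1$ on $B_{r/2}(x)$ and is supported in $B_{3r/4}(x)$. Let $\Phi$ move points along normals from height $t$ to height $(1-\zeta)t$. On $\spt T\cap B_r(x)$ we have $J_T\Phi\le1+C(r+\kappa)$, and $\Phi$ sends $B_{r/2}(x)$ into $\partial\Omega$. By \eqref{push},
\begin{equation}\label{decay}
(1-\sigma_1)\,m(x,r/2)\le C(r+\kappa)\,m(x,r).
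\end{equation}

If $m(x,r)\le\eta r^d$ with $\eta$ small, then \eqref{density} shows that we may take $\kappa=C\eta^{1/d}$. For small $\eta$ and $r_0$, \eqref{decay} then gives $m(x,r/2)\le\eta(r/2)^d$. So the bound persists at all smaller dyadic radii.

Now suppose that $x\in\mathcal C$ and $m(x,2r)\le\eta r^d$. Then $m(x',2^{-k}r)\le\eta(2^{-k}r)^d$ for all $k\geq0$ and all $x'\in\partial\Omega\cap B_r(x)$. Take $y\in\Omega\cap\spt T$ very close to $x$, let $x'$ be its nearest boundary point, and choose $k$ with $2t(y)\le2^{-k}r<4t(y)$. Then \eqref{density} gives $\eta\ge4^{-d}\omega_d$, which is false for small $\eta$. This proves the first assertion.

By monotonicity, $m(x,r)\le Cr^d$. Together with the first assertion and \eqref{decay}, this shows that for some $\kappa>0$ and all small $r$ the ball $B_r(x)$ contains a point of $\spt T$ with $t\ge\kappa r$. The second assertion now follows from \eqref{density} and the convergence of the mass measures of the blow-ups, recalled in the proof of Theorem \ref{thm2} below. \qed

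\begin{lemma}\label{paths}
Let $\sigma<1$. Consider a path in $\overline{\R^3_+}$ that is shortest for the length $\M_\sigma$ between any two of its points. Then it is either straight, or a polygon with one or two corners. Near each corner it coincides with a $\sigma$-wedge, and between two corners it runs in $\partial\R^3_+$.
\end{lemma}
\pf The only shortest path between two points of the plane is the segment that joins them. So the path meets the plane in a connected straight piece, and it is straight off the plane. Let $e$, $e'$ be the unit directions pointing away from a corner. If both point off the plane, a chord is shorter. So we may assume that $e'$ lies in the plane. Moving the corner within the plane shows that the horizontal part of $e$ equals $-\sigma e'$. \qed

\noindent{\bf Proof of Theorem \ref{thm2}}. Suppose that $\|T\|(\partial\Omega)=0$. Letting $s\to0$ in \eqref{flux} gives $\int\dv_TY\,d\|T\|\le0$. For large $A$, the field $X(y)=-y+AY(y)$ points into $\Omega$ along $\partial\Omega$. Its forward flow produces competitors, so
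$$0\le\int\dv_TX\,d\|T\|\le-d\,\M(T).$$
This contradicts $[g]\ne0$. From now on let $\sigma<1$.

(a) By Lemmas \ref{layer} and \ref{nondeg}, a family of disjoint balls of radius $s$ centered on $\mathcal C$ has at most $Cs^{1-d}=Cs^{3-n}$ members. Hence $H^{n-3}(\mathcal C)<\infty$, and $\mathcal C$ is finite if $n=3$. In that case $T$ minimizes length locally in $\Omega$, so $T\llcorner\Omega$ consists of segments with endpoints in $\mathcal C$. Near a point of $\partial\Omega\setminus\mathcal C$, the chain $T$ lies in $\partial\Omega$ and minimizes length there.

(b) The functional $\M_\sigma=\sigma\M+(1-\sigma)\|\cdot\|(\Omega)$ is lower semicontinuous, subadditive and comparable to mass. So the usual cut-and-paste proof of compactness for minimizing chains \cite[\S34]{Si} applies. Blow-ups at boundary points subconverge to local minimizers of $\M_\sigma$ in the half-space, with convergence of the measures $\|\cdot\|_\sigma$. By monotonicity these limits are cones, and the density is upper semicontinuous on $\partial\Omega$. For such a cone, the points of the boundary plane with the same density as the vertex form a subspace, along which the cone is translation invariant.

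We may therefore apply the Almgren-Federer stratification \cite{W}. Outside a set of dimension at most $n-4$, some tangent cone has the form $\R^{n-3}\times S$, where $S$ is a one-dimensional minimizing cone in $\overline{\R^3_+}$. If $n=3$, every tangent cone has this form. At a point of $\mathcal C$, Lemma \ref{nondeg} shows that $S$ contains a ray $e$ off the plane.

For $G=\Z$, assume without loss of generality that $e$ is outgoing. An incoming ray and an outgoing ray of $S$ form a path whose mass adds to that of the rest of $S$. So this path is minimizing. By Lemma \ref{paths}, every incoming ray is the flat ray $e'$ that forms a $\sigma$-wedge with $e$. Again by Lemma \ref{paths}, every outgoing ray is $e$ or $-e'$. Thus $S=kW+lL$. For $G=\Z_2$, any two rays of $S$ form a minimizing path, so $S=W$.

(c) The class $[g]$ contains a cycle in $\partial\Omega$, so $\M_\sigma(T)\le C(g)\sigma$. If $\sigma\le\frac12$ and $\mathcal C\ne\emptyset$, then Lemma \ref{nondeg} gives $\M_\sigma(T)\ge cr_0^d$. Hence $\mathcal C=\emptyset$ for small $\sigma$. Then $T\llcorner\Omega$ has compact support in $\Omega$, and \eqref{stationary} with $X(y)=y$ near this support gives $T\llcorner\Omega=0$. \qed

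\begin{remark}\label{example}{\rm
Partial wetting does occur. Let $\Omega\subset\R^3$ be a thin tubular neighborhood of a smooth simple closed curve in a horizontal plane, and suppose that the curve is not convex. Choose $g$ so that $[g]$ is the class of this curve. Let $\ell_\Omega$ be the least mass in $[g]$, and let $\ell_\partial$ be the least mass among the cycles of $[g]$ that lie in $\partial\Omega$.

We claim that $\ell_\partial>\ell_\Omega$. Otherwise some closed curve in $\partial\Omega$ would minimize length locally in $\overline\Omega$ and could not be shortened by projection to the plane. It would then be horizontal, hence a parallel of the core curve. But each parallel can be shortened in $\overline\Omega$, either by an inward displacement or by a chord across a concave arc. Consequently, for $\ell_\Omega/\ell_\partial<\sigma<1$, every minimizer has mass both in $\Omega$ and on $\partial\Omega$, and $\mathcal C\ne\emptyset$.}
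\end{remark}

\section{The contact angle at small scales}

We now consider (LdG) with $n=3$ and $0<\alpha<\frac12$. Let $u_i=u_{\ep_i}\rto T$ be minimizers, and use Fermi coordinates at $x_0\in\mathcal C$. For boundary points $x$ and radii $r\ge\ep_i^\alpha$, put
$$\sigma_i(r)=\frac{2\log(\lambda_ir)}{\log(r/\ep_i)},\qquad\nu_i^{x,r}=\frac{F(u_i^{x,r},\cdot)}{\tau\log(r/\ep_i)}.$$
Fix $\beta<\alpha$. For large $i$ and $\ep_i^\beta\le r\le1$, the numbers $\sigma_i(r)$ stay in a compact subinterval of $(0,1)$. Also $\sigma_i(\ep_i^\beta)\to\sigma_\beta$, as in \eqref{running}.

\begin{proposition}\label{local}
Suppose that $x_i\to0$, $\ep_i^\alpha\le r_i\to0$, and $\sigma_i(r_i)\to\sigma\in(0,1)$. Suppose also that the measures $\nu_i^{x_i,r_i}$ are locally bounded in $Q_1$. Then, along a subsequence, $u_i^{x_i,r_i}\rto S$ and $\nu_i^{x_i,r_i}\rightharpoonup\|S\|_\sigma$ in $Q_1$, where $S$ minimizes $\M_\sigma$ under compactly supported changes in $Q_1$.
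\end{proposition}
\pf The parameters $\ep_i/r_i$ and $\lambda_ir_i$ satisfy \eqref{strength} with $\sigma/2$ in place of $\alpha$. By Lemma \ref{collar}, Theorem \ref{CO}(i) and Proposition \ref{lower}, we may assume that $u_i^{x_i,r_i}\rto S$ and $\nu_i^{x_i,r_i}\rightharpoonup\nu\ge\|S\|_\sigma$.

Let $S'-S$ be a cycle with compact support in $Q_\rho$, where $\frac12\le\rho<1$. Choose $\rho''\in(\rho,1)$ such that the slice of $S'$ by the top and sides of $Q_{\rho''}$ is finite. Close up $S'\llcorner Q_{\rho''}$ by arcs in these faces. The result is a cycle in a smooth convex domain of $\R^3_+$ whose closure contains $Q_1$. Proposition \ref{upper} in this domain, with the data $g_0$, provides a recovery sequence $v_i$ for it.

Apply Lemma \ref{glue} to $u_i^{x_i,r_i}$ and $v_i$, with $\rho<\rho'<\rho''$. In the case (LdG), that lemma needs no hypothesis on the location of the energy. By the minimality of $u_i$ and \eqref{rescale},
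$$\nu(Q_{\rho'})\le\|S'\|_\sigma(\overline Q_{\rho'})+\nu(\overline Q_{\rho'}\setminus Q_\rho).$$
Letting $\rho'\downarrow\rho$, we get $\nu(Q_\rho)\le\|S'\|_\sigma(Q_\rho)$ for a.e.\ such $\rho$. The choice $S'=S$ gives $\nu=\|S\|_\sigma$. The general choice then shows that $S$ is minimizing. \qed

For measures on $Q_1$, let $D(\nu,\nu')$ be the supremum of $\int\phi\,d(\nu-\nu')$ over the $1$-Lipschitz functions $\phi$ with compact support in $Q_1$. These functions need not vanish on the wall.

\begin{lemma}\label{isolated}
Let $I\subset(0,1)$ be compact and let $0<\kappa<\frac18$. There is $\eta\in(0,\kappa)$ with the following property. Let $\sigma\in I$, and let $S$ be a chain mod $2$ that minimizes $\M_\sigma$ in $Q_1$. Suppose that $D(\|S\|_\sigma,\|W\|_\sigma)\le\eta$ for a $\sigma$-wedge $W$ with vertex $0$. Then $S$ coincides in $Q_{3/4}$ with a $\sigma$-wedge whose vertex lies in $B_\kappa(0)$.
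\end{lemma}
\pf Suppose not. Then there are minimizers $S_k$ for $\sigma_k\to\sigma$ that violate the conclusion, with $\|S_k\|_{\sigma_k}\rightharpoonup\|W\|_\sigma$ for some $\sigma$-wedge $W$. Decompose $S_k$ into simple curves with additive mass. By minimality none of them is closed. So each of them ends on the top or the sides of $Q_1$, and is a polygon as in Lemma \ref{paths}.

By the mass bound, only boundedly many of these polygons meet $Q_{7/8}$, and we may assume that they converge. Suppose that one of them meets $Q_{3/4}$ for all $k$. Its limit lies in $W$ and has no endpoint in $Q_{7/8}$, so it coincides there with $W$. It therefore contributes weight one to the inclined ray of $W$. Since that ray has total weight one, exactly one polygon meets $Q_{3/4}$ for large $k$.

This polygon is not straight, because $W$ is not. An inclined segment at the angle $\arccos\sigma_k$ issues from each of its corners. So any corner that stays in $Q_{3/4}$ tends to $0$. Two corners cannot both tend to $0$, since the limit would then have two inclined rays. Thus there is exactly one corner in $Q_{3/4}$, and it tends to $0$. This is a contradiction. \qed

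\noindent{\bf Proof of Theorem \ref{thm3}}. Define
$$D_i(x,r)=\inf_WD\big(\nu_i^{x,r},\|W\|_{\sigma_i(r)}\big),$$
where $W$ ranges over the $\sigma_i(r)$-wedges with vertex $0$. Fix $\beta'\in(0,\alpha)$ and $\kappa\in(0,\frac18)$. Let $\eta$ be given by Lemma \ref{isolated} for an interval $I$ that contains $\sigma_i(r)$ whenever $\ep_i^{\beta'}\le r\le1$ and $i$ is large.

\smallskip
\noindent{\it Claim 6.1. There are $\rho_0>0$ and $i_0$ with the following property. If $i\ge i_0$, $|x|\le\rho_0$, $\ep_i^{\beta'}\le r\le\rho_0$ and $D_i(x,r)<\eta$, then $D_i(x',r/2)<\eta$ for some boundary point $x'$ with $|x'-x|\le\kappa r$.}
\smallskip

Suppose that the claim fails along a sequence with $i\to\infty$, $x\to0$ and $r\to0$. We may assume that $\sigma_i(r)\to\sigma\in I$. The bound on $D_i$ gives local energy bounds, so Proposition \ref{local} applies. Its limit $S$ satisfies the hypothesis of Lemma \ref{isolated}. Hence $S$ is a $\sigma$-wedge in $Q_{3/4}$, with a vertex $y$ such that $|y|<\kappa$. Put $x'=x+ry$. The measures $\nu_i^{x,r}$ converge to $\|S\|_\sigma$ in $Q_{3/4}$, and $y+Q_{1/2}\subset Q_{5/8}$. Therefore $D_i(x',r/2)\to0$. This contradiction proves the claim.

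By Theorem \ref{thm2}(b), every tangent cone of $T$ at $x_0$ is a $2\alpha$-wedge. By Theorem \ref{thm1} and \eqref{rescale}, we can therefore choose $\rho\le\min\{\rho_0,\kappa\}$ such that $D_i(0,\rho)<\eta$ for all large $i$. Apply Claim 6.1 repeatedly, starting from $x^0=0$. We obtain boundary points $x^k$ and radii $r_k=2^{-k}\rho$ with
$$D_i(x^k,r_k)<\kappa,\qquad|x^{k+1}-x^k|\le\kappa r_k,$$
as long as $r_k\ge\ep_i^{\beta'}$. Let $x_i$ be the last of these points. Then
\begin{equation}\label{centers}
|x_i-x^k|\le2\kappa r_k\qquad\mbox{for every }k.
\end{equation}

Now let $\beta'\uparrow\alpha$ and $\kappa\downarrow0$ as $i\to\infty$. We do this so slowly that the construction remains valid and $\rho\ge1/\La_i$. Then $x_i\to x_0$. Fix $\beta\in(0,\alpha)$ and $A\ge1$. For large $i$, one of the radii $r_k$ lies in $[2A\ep_i^\beta,4A\ep_i^\beta]$. For this radius we have $D_i(x^k,r_k)\to0$ and $\sigma_i(r_k)\to\sigma_\beta$, and \eqref{centers} gives $|x_i-x^k|=o(\ep_i^\beta)$.

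Hence a subsequence of $\nu_i^{x_i,\ep_i^\beta}$ converges in $Q_A$ to $\|W\|_{\sigma_\beta}$, for a $\sigma_\beta$-wedge $W$ with vertex $0$. By a diagonal argument the convergence holds for every $A$. Proposition \ref{local}, applied at the radii $A\ep_i^\beta$, shows that the defects converge to $W$. \qed

We end with three questions that these methods leave open.

\begin{remark}{\rm
(a) Does Theorem \ref{thm3} hold for (GL)? Our proof of Proposition \ref{local} uses that the universal cover of $N$ is compact. For $N=\mathbb S^1$, one would also have to exclude a diffuse part of the energy at small scales.\\
(b) For $n\ge4$, is $\mathcal C$ a smooth $(n-3)$-dimensional manifold near the points where the tangent cone is $\R^{n-3}\times W$?\\
(c) Which contact angles can occur for stable solutions that are not minimizers?}
\end{remark}

\end{document}
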